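\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\poly}{poly}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}

\title{Logarithmic Approximation for Fast Nearest Neighbor Search in $\ell_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Nearest Neighbor Search (NNS), one stores $n$ points of a metric space so as to find quickly a stored point that is approximately closest to a given query. We consider $\ell_p^d$ for $p\ge2$ and require query time $\poly(d\log n)$. We give a randomized data structure with approximation $O(\log p)$ and $\poly(dn)$ space. This proves a conjecture of [Krauthgamer and Petruschka, SoCG 2026], who obtained approximation $p^{O(1)+\log\log p}$. More generally, for every fixed $\eps>0$, space $n^{1+\eps}\poly(d\log n)$ suffices for approximation
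\[
O\Big(1+\frac{\log(1+\sqrt{\eps p})}{\log(1+\eps)}\Big).
\]
We also prove that, for all fixed $p$ and $\eps$, this is optimal up to a universal constant among randomized decision trees, the model in which our data structure operates.
\end{abstract}

\section{Introduction}

A data structure for Nearest Neighbor Search (NNS) stores an $n$-point dataset $X$, and answers a query $q$ with a point of $X$ whose distance from $q$ is approximately minimal. Its main costs are space and query time. By a reduction of~\cite{HIM12}, it is enough to treat one distance scale at a time.

\begin{definition}
Let $c\ge1$ and $r>0$. A randomized data structure for $X\subset\ell_p^d$ solves the Approximate Near Neighbor problem, or \emph{$(c,r)$-ANN}, if for every query $q$ within distance $r$ of $X$, it returns with probability at least $2/3$ a point $x\in X$ with $\|x-q\|_p\le cr$.
\end{definition}

Our subject is the fast query-time regime, meaning query time $\poly(d\log n)$. With polynomial space, the approximation known in this regime is $O(1)$ for $p\le2$~\cite{KOR00,HIM12} and $O(\log\log d)$ for $p=\infty$~\cite{Ind01}. Since $\ell_\infty^d$ is within a constant factor of $\ell_{\log d}^d$, Krauthgamer and Petruschka~\cite{KP26} conjectured that approximation $O(\log p)$ is achievable for all $p>2$. We prove this conjecture as one point on a tradeoff curve. Define
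\[
c^*(p,\eps):=1+\frac{\ln(1+\sqrt{\eps p})}{\ln(1+\eps)}=
\begin{cases}
\Theta(\sqrt{p/\eps}) & \text{if }\eps\le1/p,\\
\Theta(\eps^{-1}\log(2\eps p)) & \text{if }1/p\le\eps\le1,\\
\Theta(1+\log p/\log(2\eps)) & \text{if }\eps\ge1.
\end{cases}
\]

\begin{theorem}\label{thm:main}
Let $2\le p<\infty$, $d\ge1$ and $\eps,r>0$, and put $\theta=\min\{\eps,1\}$. There is a randomized data structure for $(c,r)$-ANN in $\ell_p^d$ with $c=O(c^*(p,\eps))$, query time
\[
\tau=(2/\theta)^{O(1/\theta)}\poly(d\log n),
\]
and space and preprocessing time $n^{1+\eps}\tau$. All hidden constants, including the degree of the polynomial, are independent of $p$ and $\eps$.
\end{theorem}

Any fixed $\eps$, say $\eps=0.01$, gives approximation $O(\log p)$. Taking $\eps=p^{0.01}$ gives a universal constant approximation with space $n^{1+p^{0.01}}\poly(d\log n)$. Table~\ref{tbl} lists the earlier bounds. To our knowledge, even approximation $\poly(p)$ was not known with fast queries and space $\poly(dn)$.

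Our second result is that the curve $c^*$ cannot be improved by a \emph{search tree}. This is a randomized decision tree whose branching rules are arbitrary (Definition~\ref{def:tree}).

\begin{theorem}\label{thm:lower}
For every $2\le p<\infty$ and $\eps>0$ there are $C,\delta>0$ such that the following holds for all large $n$ and $d=\lceil C\ln n\rceil$. Every search tree for $(c,r)$-ANN in $\ell_p^d$ that has at most $n^{1+\eps}$ nodes and reads at most $n^\delta$ bits per query has $c=\Omega(c^*(p,\eps))$. The hidden constant is universal.
\end{theorem}

\begin{table}[t]
\centering
\begin{tabular}{lll}
\toprule
Approximation & Space & Reference\\
\midrule
$O(\log^{1/p}n\,\log\log d)$ & $\poly(dn)$ & \cite{AIK09,And09}\\
$2^{O((\log d)^{2/3}(\log\log d)^{1/3})}$ & $\poly(dn)$ & \cite{ANNRW18b}\\
$2^{O(p)}$ & $\poly(dn)$ & \cite{BG19}\\
$p^{O(1)}$ & $n^{O(\log p)}$ & \cite{KPS25}\\
$c$ & $n^{O(p/c)\log\log n}$ & \cite{BBMWWZ24}\\
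$p^{O(1)+\log\log p}$ & $\poly(dn)$ & \cite{KP26}\\
\midrule
$O(\log p)$ & $n^{1.01}$ & Theorem~\ref{thm:main}\\
$O(c)$, for $1\le c\le\log p$ & $n^{1+p^{1/c}}$ & Theorem~\ref{thm:main}\\
$O(c)$, for fixed $c\ge p$ & $n^{1+p/c^2}$ & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\caption{ANN in $\ell_p^d$, $p>2$, with query time $\poly(d\log n)$. Factors $\poly(d\log n)$ in the space are omitted.}
\label{tbl}
\end{table}

Section~\ref{sec:overview} recalls the earlier algorithms and what we take from them. Section~\ref{sec:upper} explains our approach and proves Theorem~\ref{thm:main}, and Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\subsection{Related Work}

More was known when the query time may be a small power of $n$. There, near-linear space suffices for approximation $O(p)$~\cite{ANNRW18a,KNT21}, and Andoni and Shekel Nosatzki~\cite{AN25} improved this to $O(\log p)$. Theorem~\ref{thm:main} attains their approximation with query time polylogarithmic in $n$. At the two ends of the range of $p$, our curve agrees with the space bound $n^{1+O(1/c^2)}$ for $\ell_2$ with query time $n^{o(1)}$~\cite{ALRW17}, and with the approximation $O(\log_{1+\eps}\log d)$ for $\ell_\infty$~\cite{Ind01}.

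For $\ell_\infty$, decision-tree lower bounds were proved by Andoni, Croitoru and P\u{a}tra\c{s}cu~\cite{ACP08}, and in the randomized setting by Kapralov and Panigrahy~\cite{KP12}, using the robust expansion of~\cite{PTW10}. Our lower bound follows this line, and its basic distribution is a variant of theirs. The additions are the treatment of fixed $p$ and of small $\eps$.

We also use two tools from information theory. One is the Bayesian mixture, which loses at most $\ln n$ against the best of $n$ predictors (see~\cite{CL06}). The other is channel simulation~\cite{HJMR10,LE18}. Turning communication protocols into data structures is the theme of~\cite{AJW25}.

\section{Preliminaries}

Our algorithms use unit-cost real arithmetic, including $\exp$ and $\ln$. For $a\ge0$ and $b>0$, let $h(a,b):=a\ln(a/b)-a+b$. This function is nonnegative and homogeneous of degree one. The Kullback--Leibler divergence of two distributions is $D(Q\|R)=\sum_\omega h(Q(\omega),R(\omega))$. We use the elementary bounds
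\begin{equation}\label{eq:h}
h(a,b)\le\frac{(a-b)^2}{b},\qquad
h(e^a,e^b)\le e^{\max\{a,b\}}\min\{|a-b|,|a-b|^2\}.
\end{equation}
The following is the Poisson functional representation of Li and El Gamal.

\begin{theorem}[\cite{LE18}]\label{thm:pfr}
Let $Z_1,Z_2,\dots$ be independent samples from a distribution $\nu$ on a finite set, and let $\lambda$ be a positive function with $\E_\nu\lambda=1$. Let $\Gamma_1<\Gamma_2<\cdots$ be an independent Poisson process of rate one, and let $k^*$ minimize $\Gamma_k/\lambda(Z_k)$. Then $Z_{k^*}$ has law $\lambda\nu$, and $\E[k^*\mid Z_{k^*}]\le1+\lambda(Z_{k^*})$.
\end{theorem}
\begin{proof}
The pairs $(Z_k,\Gamma_k/\lambda(Z_k))$ form a Poisson process with intensity $\lambda\nu\otimes\mathrm{Leb}$. Hence $Z_{k^*}\sim\lambda\nu$, and $\Gamma_{k^*}/\lambda(Z_{k^*})$ is an independent exponential variable of mean one. Given these two variables, the other points form the original process restricted to a subset. So the expected number of them that arrive before $\Gamma_{k^*}$ is at most $\Gamma_{k^*}$.
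\end{proof}

\section{Overview of Earlier Algorithms}\label{sec:overview}

\subsection{Mazur Maps \cite{BG19,KPS25,KP26}}

These schemes start from a crude neighbor of the query and improve it repeatedly. To do so, they map a ball around the current answer into $\ell_t$, for some $t<p$, and search there. Using $t=2$ gives approximation $2^{O(p)}$~\cite{BG19}. Using $t=p/2$ recursively gives $\poly(p)$, but each of the $\log p$ levels multiplies the space by $n$~\cite{KPS25}. Sparse covers replace this cost by a factor $O(\log p)$ per level in the approximation~\cite{KP26}. We do not use this recursion.

\subsection{Coordinate Tests \cite{Ind01,BBMWWZ24}}

Indyk's tree for $\ell_\infty$ compares one coordinate of the query with a threshold, and copies the data points near the threshold to both sides. If every threshold copies too many points, then the tails of every coordinate decay doubly exponentially. They drop below $1/d$ within distance $O(\log\log d)$, so the dataset has a dense ball. Bao et al.\ center the data coordinate by coordinate, and show that after a random rescaling, $2^{O(p)}$ coordinates of $\ell_p^d$ play the role of the $d$ coordinates of $\ell_\infty^d$.

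Together these two ideas suggest $\log\log2^{O(p)}=O(\log p)$, and we borrow both. The difficulty is that a test in $\ell_p$ occasionally separates the query from its neighbor, and a fast query cannot compensate by trying $n^{\Omega(1)}$ trees. We therefore lower the weight of a point that disagrees with a test, rather than discard it.

\section{$(O(\log p),r)$-ANN with $n^{1+\eps}\poly(d\log n)$ Space}\label{sec:upper}

We begin with the intuition for Theorem~\ref{thm:main}. Imagine that the query sends random symbols, while the data structure maintains a posterior distribution on $X$. The query draws the next symbol from a distribution $Q_q$. Each data point $x$ predicts it by a distribution $P_x$, and $R$ denotes the posterior average of these predictions. With shared randomness, the symbol can be sent using about $D(Q_q\|R)$ nats. Meanwhile, the log-posterior of the near neighbor $x^*$ grows in expectation by $D(Q_q\|R)-D(Q_q\|P_{x^*})$, and its total growth is at most $\ln n$. So if
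\[
D(Q_q\|P_{x^*})\le\tfrac{\eps}{1+\eps}\,D(Q_q\|R),
\]
then the whole conversation takes about $(1+\eps)\ln n$ nats, and we can hope to precompute all $n^{1+\eps}$ conversations. We will ensure such an inequality unless $q$ is close to a center $m$ determined by the posterior. In that case, the data point nearest to $m$ is a good answer.

A symbol names a coordinate and a sign. Its probability is proportional to $e^y$, where $y$ grows with the normalized distance from $m$ in that direction. The inequality above allows a unit shift to change $y$ by about $\sqrt{\eps y}+\eps y$. At this rate, $y$ reaches $p$ after $O(c^*(p,\eps))$ steps. From then on $e^y$ need only grow like a $p$-th power, which lets us add up the coordinates.

We now fix some conventions. Scale so that $r=1$. We may assume $p\le\log_2(4d)$, since for larger $p$ the norm is within factor $2$ of $\ell_{\log_2(4d)}$. Thus $2^{O(p)}=\poly(d)$. We may assume $\eps\le p$, since $c^*(p,p)=O(1)$. Finally, it suffices to obtain space $n^{1+O(\eps)}\tau$, because scaling $\eps$ by a constant changes $c^*$ by a constant factor.

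\subsection{One Coordinate}

For $y\ge0$, define the increasing functions
\[
s(y):=10^{-4}\Big(\sqrt{\theta(1+y)}+\theta(1+y)\Big)+\mathbf 1_{\{\eps>1\}}\,\eps^{1/3}\max\{y-5,0\},\qquad T(y):=y+s(y).
\]
Let $J$ be the least integer for which the $J$-th iterate satisfies $T^J(0)\ge p$. Then
\begin{equation}\label{eq:J}
\theta^{-1/2}\le J=O(c^*(p,\eps)).
\end{equation}
The lower bound holds because $s\le\sqrt\theta$ on $[0,2]$. If $\eps\le1$, doubling $1+y$ from a value $z$ takes $O(\min\{\sqrt{z/\eps},1/\eps\})$ steps, and we sum this over the powers of two $z\le p+1$. If $\eps>1$, then $y$ reaches $10$ in $O(1)$ steps, and every further step multiplies it by at least $1+\eps^{1/3}/2$.

For $j\ge0$, put $\Delta_j:=(1+1/J)^j$ and $t_j:=J(\Delta_j-1)$, so that $t_{j+1}-t_j=\Delta_j$. For $j\ge J$, put $z_j:=p+p\ln(\Delta_j/\Delta_J)$. Given a cap $\Lambda\ge3$, to be chosen later, define
\[
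\tilde y_j:=\begin{cases}0&\text{if }j<0,\\ T^j(0)&\text{if }0\le j<J,\\ z_j-\ln(z_j/p)&\text{if }j\ge J,\end{cases}
\qquad y_j:=\min\{\tilde y_j,\ln\Lambda\}.
\]
Write $V(y):=e^y(1+y)$.

\begin{claim}\label{clm:profile}
For all $j$ we have $y_j\le y_{j+1}\le T(y_j)$. For all $j\ge0$ we have
$\min\{e^{-p}\Delta_j^p,\Lambda\}\le V(y_j)\le e^{2p}\Delta_j^p$.
\end{claim}
\begin{proof}
It suffices to treat $\tilde y_j$. Note that $\tilde y_J=p$. For $j<J$ the first assertion is immediate, and the second follows from $1\le V(\tilde y_j)\le e^{2p}$ and $1\le\Delta_j\le e$.

Let $j\ge J$. The definition of $J$ gives $p\le Js(p)$, and hence
\[
0\le\tilde y_{j+1}-\tilde y_j\le z_{j+1}-z_j\le p/J\le s(p)\le s(\tilde y_j).
\]
Since $z_j/2\le\tilde y_j\le z_j$, the value $V(\tilde y_j)=pe^{z_j}(1+\tilde y_j)/z_j$ lies in $[e^{z_j},2pe^{z_j}]$. Finally, $e^{z_j}=(e\Delta_j/\Delta_J)^p$ lies in $[\Delta_j^p,e^p\Delta_j^p]$.
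\end{proof}

Let $j(u)$ be the index with $t_{j(u)}\le u<t_{j(u)+1}$, and set $j(u)=0$ for $u<0$. The query will use the step function $\Psi(u):=\exp(y_{j(u)})$. The data points will use the continuous function $\Phi$ that equals $1$ on $(-\infty,0]$ and whose logarithm interpolates linearly between the values $\ln\Phi(t_j)=y_{j-2}$. Both functions take values in $[1,\Lambda]$, and
\begin{equation}\label{eq:Phi}
y_{j(v)-2}\le\ln\Phi(v)\le y_{j(v)-1}.
\end{equation}

\begin{lemma}\label{lem:coord}
Let $u,v\in\R$ and $K_+,K_-\in[1,3]$. Let $\chi=0$ if $K_+,K_-\ge2$, and $\chi=1$ otherwise. Put $g:=\chi+\sum_\pm h(\Psi(\pm u),K_\pm)$. Then
\begin{enumerate}
\item[(a)] $g\ge\frac1{600}(\Psi(u)+\Psi(-u))$ and $g\ge\frac1{300}\min\{(|u|/6J)^p,\Lambda\}$;
\item[(b)] $\sum_\pm h(\Psi(\pm u),\Phi(\pm v))\le\eta g+\theta\,2^{O(p)}|u-v|^p$, where $\eta=\frac{C_0\eps}{1+C_0\eps}$.
\end{enumerate}
Here $C_0\ge1$ and the hidden constant are universal. In particular, they do not depend on $\Lambda$.
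\end{lemma}
\begin{proof}
By symmetry assume $u\ge0$, so that $\Psi(-u)=1$. Put $a:=y_{j(u)}$. Since $h(1,K)>0.3$ for $K\ge2$, we have
\[
g\ge0.3+h(e^a,K_+)\ge\max\{0.3,\ e^a(a-2.1)\}\ge V(a)/300.
\]
Part (a) follows, using Claim~\ref{clm:profile} and $\Delta_{j(u)}\ge u/(2J)$.

For part (b), we bound the two terms separately. Call a sign \emph{near} if $|j(\pm u)-j(\pm v)|\le1$, and \emph{far} otherwise. If the minus sign is near, then $\Phi(-v)=1$ by~\eqref{eq:Phi}, and its term vanishes.

Suppose the plus sign is near, and put $b:=\ln\Phi(v)$. By~\eqref{eq:Phi} and Claim~\ref{clm:profile}, we have $b\le a\le T^3(b)$. We show that $h(e^a,e^b)\le\eta g$.
\begin{itemize}
\item Suppose $\eps\le1$ or $b\le3$. Then the last term of $s$ vanishes at $b$, $T(b)$ and $T^2(b)$, and $a-b\le4\cdot10^{-4}(\sqrt z+z)$ for $z=\theta(1+a)$. Apply~\eqref{eq:h}, using the square if $z\le1$ and the first power otherwise. This gives $h(e^a,e^b)\le8\cdot10^{-4}\theta V(a)\le\theta g/2\le\eta g$.
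\item Suppose $\eps>1$ and $b>3$. Since $T(y)\le3\eps^{1/3}y$ for $y\ge3$, we have $a\le27\eps b$, and so $g=O(V(a))=O(\eps e^ab)$. On the other hand,
\[
g-h(e^a,e^b)\ge h(e^a,K_+)-h(e^a,e^b)\ge e^a(b-\ln3-1)\ge e^ab/4.
\]
For large enough $C_0$, this is at least $g/(1+C_0\eps)=(1-\eta)g$.
\end{itemize}

Now consider a far sign. Let $j$ be the larger of its two indices, and let $\ell\ge2$ be their difference. Both $\ln\Psi(\pm u)$ and $\ln\Phi(\pm v)$ lie in $[y_{j-\ell-2},y_j]$, so they differ by at most $\min\{y_j,(\ell+2)s(y_j)\}$. By~\eqref{eq:h}, the term of this sign is at most $V(y_j)$. If $\eps\le1$, it is also $O(\theta\ell^2)V(y_j)$. Since $\theta J^2\ge1$, in all cases it is at most
\[
O(\theta)\min\{\ell,J\}^2\,e^{2p}\Delta_j^p.
\]
Finally, $|u-v|\ge\Delta_{j-1}+\dots+\Delta_{j-\ell+1}\ge\min\{\ell,J\}\Delta_j/(2e)$. As $p\ge2$, the term is at most $\theta\,2^{O(p)}|u-v|^p$.
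\end{proof}

\subsection{One Symbol}

Set $\Lambda:=dC_1^p=\poly(d)$, where $C_1$ is a large universal constant. Let $\mu$ be a distribution on finitely many points in a cube of side $10d$. For each coordinate $i$, we choose a center $m_i$ and a scale $\sigma_i\ge d^{-1/p}$ so that the averages $K_{i,\pm}:=\E_{x\sim\mu}\Phi(\pm(x_i-m_i)/\sigma_i)$ satisfy
\begin{equation}\label{eq:norm}
K_{i,+},K_{i,-}\le3,\qquad\text{and either }\ K_{i,+},K_{i,-}\ge2\ \text{ or }\ \sigma_i=d^{-1/p}.
\end{equation}
Such a choice exists. For a fixed scale $\sigma$, one average is nonincreasing in $m_i$ and the other is nondecreasing, and they cross within the side of the cube. Their common value $K(\sigma)=\min_{m_i}\max_\pm K_{i,\pm}$ is continuous and equals $1$ at $\sigma=10d$. Take $\sigma_i=d^{-1/p}$ if $K(d^{-1/p})\le2.5$, and otherwise solve $K(\sigma_i)=2.5$. Since $\ln\Phi$ is $(\ln\Lambda)$-Lipschitz, $\ln K_{i,\pm}$ is $\poly(d)$-Lipschitz in $(m_i,\sigma_i)$ throughout this range. So two nested binary searches of $O(\log(2d))$ steps achieve~\eqref{eq:norm}. We call the $4d$ numbers $m_i,\sigma_i,K_{i,\pm}$ the \emph{summary} of $\mu$.

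The alphabet is $\{0\}\cup([d]\times\{+,-\})$. Let $S:=\sum_i\sigma_i^p$, and let $\gamma\le1/(4\Lambda)$ be a parameter. For $q,x\in\R^d$, define distributions by
\[
Q_q(i,\pm):=\frac{\gamma\sigma_i^p}{S}\Psi\Big(\pm\frac{q_i-m_i}{\sigma_i}\Big),\qquad
P_x(i,\pm):=\frac{\gamma\sigma_i^p}{S}\Phi\Big(\pm\frac{x_i-m_i}{\sigma_i}\Big),
\]
with the remaining mass, which is at least $1/2$, on the symbol $0$. Let $R:=\E_{x\sim\mu}P_x$, so that $R(i,\pm)=\gamma\sigma_i^pK_{i,\pm}/S$. All three distributions can be computed from the summary. For $Q\in\{Q_q,P_x\}$ we have
\begin{equation}\label{eq:ratio}
Q(i,\pm)\le\Lambda R(i,\pm),\qquad R(0)\ge1-6\gamma,\qquad 2\gamma\le1-Q(0)\le2\gamma\Lambda.
\end{equation}

\begin{lemma}\label{lem:symbol}
One can choose $C_1$, and an integer $1/\gamma=\poly(2d/\theta)$, so that for every $\mu$ the following holds. If $\|q-m\|_p>6C_1J$ and $\|q-x\|_p\le1$, then
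\[
D(Q_q\|R)\ge\frac{1-Q_q(0)}{1200}
\qquad\text{and}\qquad
D(Q_q\|P_x)\le\frac{2C_0\eps}{1+2C_0\eps}\,D(Q_q\|R).
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:coord} to each coordinate, with $u=(q_i-m_i)/\sigma_i$ and $v=(x_i-m_i)/\sigma_i$. Denote the resulting quantities by $g_i$ and $\chi_i$, and put $G:=\sum_i\sigma_i^pg_i$ and $D:=D(Q_q\|R)$. By part (a) and $\sigma_i^p\ge1/d$,
\[
G\ge\tfrac1{300}\min\{(\|q-m\|_p/6J)^p,\ \Lambda/d\}\ge C_1^p/300\ge2.
\]
By~\eqref{eq:norm}, $\sum_i\sigma_i^p\chi_i\le1$. Dropping the term of the symbol $0$ from $D$, we get
\[
D\ge\frac\gamma S(G-1)\ge\frac{\gamma G}{2S}\ge\frac{1-Q_q(0)}{1200},
\]
where the last step uses part (a) again. This is the first assertion.

For the second, let $\beta:=\frac{2C_0\eps}{1+2C_0\eps}-\eta$. Since $\eps\le p$, we have $\beta=\Omega(\theta/p)$. By part (b), $\|q-x\|_p\le1$ and $\eta\le C_0\theta$, the nonzero symbols contribute to $D(Q_q\|P_x)$ at most
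\[
\frac\gamma S\big(\eta G+\theta2^{O(p)}\big)
\le\eta D+\frac\gamma S\,\theta2^{O(p)}
\le\Big(\eta+\frac{\theta2^{O(p)}}{G}\Big)D
\le\Big(\eta+\frac\beta2\Big)D,
\]
provided $C_1$ is large enough. By~\eqref{eq:h} and~\eqref{eq:ratio}, the symbol $0$ contributes at most $8\gamma^2\Lambda^2$, whereas $D\ge\gamma/600$. So its contribution is at most $\beta D/2$ once $\gamma\le\beta/(10^4\Lambda^2)$.
\end{proof}

\subsection{The Data Structure}

It remains to precompute the conversations. We send the symbols in blocks, because simulating a channel has an overhead for each use.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Impose a randomly shifted grid of side $10d$, and treat each nonempty cell separately. A query finds its cell by binary search. It is separated from its near neighbor $x^*$ with probability at most $\|q-x^*\|_1/(10d)\le1/10$. From now on, $X$ denotes the at most $n$ points in one cell.

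Let $B$ be the least positive integer with $2+\ln(4B/\theta)\le\theta(B-1)$, so $B=O(\theta^{-1}\log(2/\theta))$. Let $\eps'=O(\eps)$ be as in Claim~\ref{clm:move} below, and set
\[
\ln N:=10(\eps'\ln n+\theta B+1),\qquad H:=1+\log_2(nN),\qquad M:=\lceil10H(e^{B+12}\Lambda+1)\rceil.
\]
Put $a_k:=\frac{\theta}{4B}k^{-1-\theta}$, and note that $B\sum_{k\ge1}a_k\le1/2$.

\medskip\noindent\emph{Preprocessing.}
A \emph{state} is a nonzero weight vector $w\in\R_{\ge0}^X$. Normalizing it gives a distribution $\mu$, and hence a summary and distributions $Q_q,P_x,R$. A \emph{step} from $w$ draws a symbol $\omega\sim R$ and replaces each $w(x)$ by $w(x)P_x(\omega)/R(\omega)$. This preserves both the total weight and the support. A \emph{segment} is a run of steps that ends at the first nonzero symbol or after $1/\gamma$ steps, whichever comes first. A \emph{path} consists of $B$ consecutive segments.

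We build a tree whose nodes are states, starting with the all-ones vector at the root. At a node $w$, sample $M$ independent paths from $w$. For every step of every path, store the summary, the symbol drawn, and a point of the support that is nearest to the center $m$. For each $k\in[M]$ and $j\in[B]$, form the child $(k,j)$ as follows. Take the state after $j$ segments of path $k$, multiply it by $a_k$, and set to zero all entries smaller than $1/N$. If nothing remains, omit the child.

The total weight at depth $t$ is at most $n2^{-t}$, and every nonzero entry of a node is at least $1/N$. Hence the tree has at most $H$ levels, and the supports of its nodes have total size at most $2nN$. The same bound holds for all grid cells together. Processing a node takes time $(MB/\gamma)\poly(2d/\theta)$ per point of its support. The space and preprocessing time are therefore $nN\cdot e^{O(B)}\poly(d\log n)=n^{1+O(\eps)}\tau$.

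\medskip\noindent\emph{Query.}
Start at the root. If a point stored at the current node is within distance $12C_1J+1$ of $q$, return it. Otherwise, for each path $k$, compute the running product of $Q_q(\omega)/R(\omega)$ over its steps. Let $j_k$ be the first segment at whose end the product is at least $e^B$, or $j_k=B$ if there is none. Let $\lambda_k$ be the product at the end of segment $j_k$. Draw fresh Poisson arrival times $\Gamma_1<\dots<\Gamma_M$, and move to the child $(k,j_k)$ that minimizes $\Gamma_k/\lambda_k$. If that child was omitted, fail. The running time is $e^{O(B)}\poly(d\log n)=\tau$, and by~\eqref{eq:J} any returned point has the promised approximation.

\medskip\noindent\emph{Success probability.}
Fix $q$ and $x^*\in X$ with $\|q-x^*\|_p\le1$. Call a step \emph{terminal} if its center satisfies $\|q-m\|_p\le6C_1J$. If $x^*$ is in the support of a node and one of its paths has a terminal step, then the point stored for that step is within distance $6C_1J+1$ of $m$. In this case the query succeeds on reaching the node.

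We analyze an \emph{ideal query}, which differs from the real one in three ways. It sees infinitely many paths at each node. It uses $Q:=P_{x^*}$ at terminal steps, and $Q:=Q_q$ at the others. And it also cuts a path at the end of the first segment containing a terminal step. In each \emph{move}, it selects an index $k^*$ and forms the child $(k^*,j_{k^*})$. It then \emph{wins} and stops if the selected prefix has a terminal step. Otherwise, it \emph{loses} and stops if the weight of $x^*$ has been set to zero. It makes at most $H$ moves.

The running product is a martingale and is stopped at a bounded stopping time, so $\E\lambda_k=1$. By Theorem~\ref{thm:pfr}, the selected prefix is distributed as if its symbols were drawn from $Q$. By~\eqref{eq:ratio}, one segment multiplies the product by at most $(1-6\gamma)^{-1/\gamma}\Lambda\le e^{12}\Lambda$, so $\lambda_k\le e^{B+12}\Lambda$. Theorem~\ref{thm:pfr} and Markov's inequality now show that, with probability at least $9/10$, every move has $k^*\le M$. On this event the real query follows the ideal one until it returns a point or the ideal one loses. In particular, it succeeds if the ideal query wins.

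For a single move, let $L:=\ln(1/a_{k^*})$, and let $Y$ be the sum of $\ln(P_{x^*}(\omega)/R(\omega))$ over the selected prefix. Before small entries are removed, the move multiplies the total weight by $e^{-L}$ and the weight of $x^*$ by $e^{Y-L}$.

\begin{claim}\label{clm:move}
Condition on the history before a move, and let $\pi$ be the probability that this move wins. Then $\E e^{Y-L}\le1$ and $\E L\le(1+\eps')\E Y+\theta B\pi$, where $\eps'$ is a universal constant times $\eps$.
\end{claim}
\begin{proof}
For fixed $(k,j)$, the product of $P_{x^*}(\omega)/R(\omega)$ over the first $j$ segments of path $k$ has mean one. Bounding the selected child by the sum over all children gives $\E e^{Y-L}\le B\sum_ka_k\le1$.

Write $\lambda:=\lambda_{k^*}$ and $I:=\E\ln\lambda$. By the chain rule, $I$ is the expected sum of $D(Q\|R)$ over the selected prefix. Likewise, $\E Y$ is the expected sum of $D(Q\|R)-D(Q\|P_{x^*})$. The subtracted term vanishes at terminal steps, and Lemma~\ref{lem:symbol} bounds it at the other steps. Thus
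\begin{equation}\label{eq:IY}
I\le(1+2C_0\eps)\,\E Y.
\end{equation}
By Theorem~\ref{thm:pfr}, Jensen's inequality and $\E[1/\lambda]=1$,
\[
\E\ln k^*\le\E\ln(1+\lambda)\le\E[\ln\lambda+1/\lambda]=I+1.
\]
The choice of $B$ then gives
\begin{equation}\label{eq:L}
\E L\le(1+\theta)(I+1)+\ln(4B/\theta)\le(1+\theta)I+\theta(B-1).
\end{equation}

If the move does not win, then either $\lambda\ge e^B$, or the prefix consists of $B$ segments without a terminal step. The first event has probability at most $\E\ln(1+\lambda)/B\le(I+1)/B$. To bound the second, use Lemma~\ref{lem:symbol}: the expected sum of $1-Q(0)$ over the nonterminal steps of the prefix is at most $1200I$. This expectation equals the expected number of nonzero symbols drawn at these steps. By~\eqref{eq:ratio}, it is also at least $2\gamma$ times the expected number of these steps. Every segment has a nonzero symbol or $1/\gamma$ steps, so the second event has probability at most $1800I/B$.

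Altogether $B-1\le1801I+B\pi$. Substituting this into~\eqref{eq:L} and applying~\eqref{eq:IY} proves the claim.
\end{proof}

Let $\bar L$ and $\bar Y$ be the sums of $L$ and $Y$ over all moves, and put $Z:=\bar L-\bar Y$. Just before the last removal of small entries, $x^*$ has weight $e^{\bar Y-\bar L}$ and the total weight is at most $ne^{-\bar L}$. Hence $\bar Y\le\ln n$. At most one move wins, so Claim~\ref{clm:move} yields
\[
\E Z\le\eps'\,\E\bar Y+\theta B\le\eps'\ln n+\theta B,\qquad\E e^{-Z}\le1.
\]
The ideal query can lose only if $Z>\ln N$. By Markov's inequality for the nonnegative variable $Z+e^{-Z}$, this has probability at most $1/10$. Adding the failure probabilities of the grid and of the bound $k^*\le M$, the real query succeeds with probability at least $7/10$.
\end{proof}

\section{A Matching Lower Bound for Search Trees}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}.

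\begin{definition}\label{def:tree}
A \emph{search tree} preprocesses $X$ into a rooted ordered tree. Every node has a nonempty binary label, which determines its number of children, and every leaf names a point of $X$. A query walks from the root to a leaf and returns the point named there. The next child is an arbitrary function of $q$, the labels read so far, and a random string shared with the preprocessing. The tree \emph{reads $b$ bits} if the labels on every root-to-leaf path have total length at most $b$.
\end{definition}

Indyk's data structure has this form. So does ours, once each stored point is made a leaf and the stored reals are given finite precision.

The plan is to plant a near neighbor in a random dataset, in such a way that information about the query says noticeably less about the planted point. A tree with few nodes then cannot single out that point. To formalize this, let $(x,q)$ be a pair of finitely supported random variables with laws $\mu$ and $\pi$. For a distribution $\nu$ of $q$, let $\nu'$ be the distribution of $x$ obtained by keeping the conditional law of $x$ given $q$. Call the pair \emph{$\eta$-contracting} if $D(\nu'\|\mu)\le\eta D(\nu\|\pi)$ for all $\nu$. We use several standard inequalities that can be found in~\cite{BLM13}.

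\begin{lemma}\label{lem:pair}
Suppose that $c^*(p,\eps)$ exceeds a large universal constant. There is a pair $(x,q)$ of finitely supported integer random variables with $|x-q|=1$ that is $\eta$-contracting for some $\eta<1/(1+\eps)$, and such that $(\E|q-x'|^p)^{1/p}=\Omega(c^*(p,\eps))$ for an independent copy $x'$ of $x$.
\end{lemma}
\begin{proof}
Let $\rho\ge4$, and let $L\ge2$ be even. Choose an edge $\{j,j+1\}$, $0\le j\le L$, with probability $w_j$, where $w_j=e^{-\rho^j}$ for $j\ge1$ and $w_0\ge1/2$ is the remaining mass. Let $\xi$ be its even endpoint and $\zeta$ its odd endpoint, with laws $\mu_0$ and $\pi_0$. We first show that $(\xi,\zeta)$ is $(C_2/\rho)$-contracting for a universal constant $C_2\ge2$.

Write $\nu=f\pi_0$ and $\nu'=g\mu_0$. Put $\Upsilon(t):=|t|\ln(1+|t|)$, so that $h(1+t,1)=\Theta(\Upsilon(t))$ for $t\ge-1$. For even $j\ge2$, let $\lambda=w_j/\mu_0(j)$ and $t_\pm=f(j\pm1)-1$. Then $g(j)-1=(1-\lambda)t_-+\lambda t_+$, and so
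\[
\Upsilon(g(j)-1)\le4\Upsilon(t_-)+4\Upsilon(\lambda t_+).
\]
For the first term, note that $\mu_0(j)\le2w_{j-1}=O(1/\rho)\pi_0(j-1)$. For the second, note that $|t_+|\le1/w_j$. The inequality $1+\lambda t\le(1+t)^{2/\rho}$ holds at $t=0$. It also holds at $t=1/w_j$, because $1+1/w_{j-1}\le w_j^{-2/\rho}$. By concavity it holds in between, and thus $\mu_0(j)\Upsilon(\lambda t_+)\le(2/\rho)\pi_0(j+1)\Upsilon(t_+)$. Summing over $j$,
\[
W:=\sum_{j\ge2\text{ even}}\mu_0(j)h(g(j),1)=O(1/\rho)\,D(\nu\|\pi_0).
\]
For the remaining vertex $0$, we use~\eqref{eq:h}, $\E_{\mu_0}g=1$, Cauchy--Schwarz, and $(\sqrt t-1)^2\le h(t,1)$:
\[
\mu_0(0)h(g(0),1)\le2\Big(\sum_{j\ge2\text{ even}}\mu_0(j)(g(j)-1)\Big)^2\le2W\,\E_{\mu_0}(\sqrt g+1)^2\le8W.
\]
This proves the contraction bound.

Now set $\rho:=2C_2(1+\eps)$, $\eta_0:=C_2/\rho$ and $k:=\max\{1,\lfloor1/(2\eps)\rfloor\}$. Take $k$ independent copies $(\xi_u,\zeta_u)$ and an independent uniform $U\in[k]$, and define
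\[
q:=\zeta_1+\dots+\zeta_k,\qquad x:=q-\zeta_U+\xi_U.
\]
Clearly $|x-q|=1$. Given $\nu$, lift it to a law of $(\zeta_1,\dots,\zeta_k)$ with the same density, and hence the same divergence $D:=D(\nu\|\pi)$. Let $D_u$ be the divergence of its marginal without $\zeta_u$. By the chain rule, replacing $\zeta_u$ with $\xi_u$ leaves divergence at most $D_u+\eta_0(D-D_u)$. Han's inequality states that $\sum_uD_u\le(k-1)D$. By convexity and data processing, $(x,q)$ is therefore $\eta$-contracting with $\eta=1-(1-\eta_0)/k$. If $k=1$ then $\eta=\frac1{2(1+\eps)}$, and otherwise $\eta\le1-\eps$. In both cases $\eta<1/(1+\eps)$.

It remains to choose $L$. Let $q'=\sum_u\zeta'_u$ be an independent copy of $q$. By the triangle inequality, it suffices to show $\|q-q'\|_{L_p}=\Omega(c^*)$.
\begin{itemize}
\item If $\rho^2\le p/k$, take the largest even $L$ with $\rho^L\le p/k$. With probability at least $(w_L/2)^k\ge e^{-2p}$, every $\zeta_u$ equals $L+1$ and every $\zeta'_u$ equals $1$. Hence $\|q-q'\|_{L_p}\ge kL/e^2=\Omega(k\log_\rho(p/k))=\Omega(c^*)$.
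\item If $\rho^2>p/k$, take $L=2$. Here $\eps\le1$, since otherwise $c^*=O(1)$. So $\rho=O(1)$, $p=O(k)$ and $c^*=\Theta(\sqrt{pk})$. The variables $\zeta_u-\zeta'_u$ are independent and symmetric, with $\E|\zeta_u-\zeta'_u|=\Omega(1)$. By Jensen's inequality, $\|q-q'\|_{L_p}$ is at least a constant times the $L_p$ norm of a sum of $k$ random signs. By the standard binomial tail estimate, that norm is $\Omega(\min\{k,\sqrt{pk}\})=\Omega(c^*)$.\qedhere
\end{itemize}
\end{proof}

The next lemma turns contraction into a bound on probabilities. It is a version of the blowing-up argument of Ahlswede, G\'acs and K\"orner~\cite{AGK76}. From here on, $x$ and $q$ denote vectors whose $d$ coordinates are independent copies of the pair.

\begin{lemma}\label{lem:blow}
Fix an $\eta$-contracting pair with $\eta\le1$, and fix $\alpha,C>0$. There is $\delta_0>0$ such that for all large $n$, $d=\lceil C\ln n\rceil$, and all sets $A,F$ with $\Pr[x\in F\mid q\in A]\ge n^{-\delta_0}$,
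\[
\ln\frac1{\mu^d(F)}\le\eta\ln\frac1{\pi^d(A)}+\alpha\ln n.
\]
\end{lemma}
\begin{proof}
The product pair is also $\eta$-contracting. Indeed, in the chain rule for $D(\nu'\|\mu^d)$, conditioning $x_i$ on $q_{<i}$ instead of $x_{<i}$ can only increase the $i$-th term, by convexity. Contraction then applies to each term.

Let $\kappa:=n^{-\delta_0}/2$ and $A':=\{q\in A:\Pr[x\in F\mid q]\ge\kappa\}$. Then $\pi^d(A')\ge\kappa\pi^d(A)$. Let $\nu$ be $\pi^d$ conditioned on $A'$, so that $D(\nu'\|\mu^d)\le\eta\ln(1/(\kappa\pi^d(A)))$.

Let $f$ be the Hamming distance to $F$. Given $q$, the coordinates of $x$ are independent, so McDiarmid's inequality gives $\E_{\nu'}f\le\sqrt{d\ln(1/\kappa)}$. If $\mu_{\min}$ is the smallest atom of $\mu$, then for $\lambda>0$,
\[
\E_{\mu^d}e^{-\lambda f}\le\sum_{z\in F}\prod_i\big(\mu(z_i)+e^{-\lambda}\big)\le\mu^d(F)\exp(de^{-\lambda}/\mu_{\min}).
\]
The variational formula for divergence now gives
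\[
D(\nu'\|\mu^d)\ge-\lambda\E_{\nu'}f-\ln\E_{\mu^d}e^{-\lambda f}
\ge\ln\frac1{\mu^d(F)}-\lambda\sqrt{d\ln(1/\kappa)}-\frac{de^{-\lambda}}{\mu_{\min}}.
\]
Choose first a large constant $\lambda$, and then a small enough $\delta_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Since $c\ge1$, we may assume that $c^*$ is large and use the pair of Lemma~\ref{lem:pair}. Draw $X=(x^1,\dots,x^n)$ independently from $\mu^d$. Draw a uniform index $I$, and draw $q$ from its conditional law given $x=x^I$. Then $\|q-x^I\|_p=d^{1/p}$, which by scaling we take to be $r$. For $C=C(p,\eps)$ large enough, Hoeffding's inequality shows that with probability at least $1-1/n$, all other points are at distance $\Omega(c^*)r$ from $q$. It thus suffices to show that a deterministic search tree with $n^{1+\eps}$ nodes, reading $b=n^\delta$ bits, returns $x^I$ with probability $o(1)$.

We compare this distribution with the \emph{null} distribution, in which $q\sim\pi^d$ is independent of $X$. Choose $\alpha>0$ with $\eta(1+\eps)\le1-3\alpha$, take $\delta_0$ from Lemma~\ref{lem:blow}, and set $\delta:=\min\{\alpha,\delta_0\}/3$.

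The walk has at most $b$ rounds, each of which reads one label. Fix a round. Each possible history of labels and chosen children before this round is produced by a product set $A\times\X$ of queries and datasets. Its null probability is $\pi^d(A)\Pr[\X]$. Reading the next label shrinks $\X$ to a set $\X'$ and leaves $A$ unchanged. Put $\lambda_A(z):=\Pr[q\in A\mid x=z]/\pi^d(A)$. For $X\in\X$, the probability that the dataset is $X$, that $I=i$, and that this history occurs is
\begin{equation}\label{eq:planted}
\tfrac1n\Pr[X]\,\pi^d(A)\,\lambda_A(x^i).
\end{equation}
Call $z$ \emph{heavy} for $A$ if $\lambda_A(z)>n^{1-\alpha}$. Let $\nu_i$ be the law of $x^i$ conditioned on $X\in\X$, and call $i$ \emph{exposed} in $\X$ if $\nu_i(x^i)>2\mu^d(x^i)$. We bound two bad events for this round.

\medskip\noindent\emph{Event 1: $I$ is not exposed in $\X$, and $x^I$ is heavy for $A$.}
By~\eqref{eq:planted}, its probability is at most
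\[
2\sum_{\text{histories}}\pi^d(A)\Pr[\X]\cdot\Pr[x\text{ is heavy for }A\mid q\in A].
\]
The heavy points have $\mu^d$-measure less than $n^{-(1-\alpha)}$, by Markov's inequality. So if $\pi^d(A)\ge n^{-1-\eps-\alpha}$, then Lemma~\ref{lem:blow} and the choice of $\alpha$ make the last factor smaller than $n^{-\delta_0}$. The remaining histories have total null probability at most $n^{-\alpha}$, because for each fixed $X$ at most $n^{1+\eps}$ histories can occur. Hence Event 1 has probability at most $2n^{-\delta_0}+2n^{-\alpha}$.

\medskip\noindent\emph{Event 2: $x^I$ is not heavy for $A$, and either $I$ is exposed in $\X'$ or the node is a leaf naming $x^I$.}
By~\eqref{eq:planted}, its probability is at most $n^{-\alpha}$ times one plus the null expectation of the number of indices exposed in $\X'$. Let $\nu'_i$ be the law of $x^i$ conditioned on $\X'$. Since the data points are independent, $\sum_iD(\nu'_i\|\mu^d)\le\ln(1/\Pr[\X'])$. Also $h(a,a')\ge a/6$ whenever $a>2a'$. So, conditioned on $\X'$, the expected number of exposed indices is at most $6\ln(1/\Pr[\X'])$. For fixed $q$, the possible sets $\X'$ are disjoint, and there are at most $4^b$ of them. Thus the null expectation of $\ln(1/\Pr[\X'])$ is $O(b)$, and Event 2 has probability $O(bn^{-\alpha})$.

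\medskip
Initially no index is exposed. If neither event occurs in any round, then by induction $I$ is never exposed and $x^I$ is not returned. A union bound over the rounds shows that $x^I$ is returned with probability $O(bn^{-\delta_0}+b^2n^{-\alpha})=O(n^{-\delta})$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:lower} concerns search trees, for fixed $p$ and $\eps$. It does not rule out a general data structure with constant approximation, polynomial space and fast queries. That question remains open, as it does for $\ell_\infty$.
\end{remark}

\begin{remark}
The factor $(2/\theta)^{O(1/\theta)}$ in Theorem~\ref{thm:main} comes from scanning $e^{O(B)}$ paths at each node. It is a constant for fixed $\eps$, and it stays polylogarithmic in $n$ down to $\eps=\log\log\log n/\log\log n$. We do not know whether it can be made polynomial in $1/\eps$.
\end{remark}

\end{document}
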